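\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Dissipative Preparation of Quantum Hall States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Ac}{{\cal A}}
\newcommand{\Hc}{{\cal H}}
\newcommand{\Lc}{{\cal L}}
\newcommand{\Dc}{{\cal D}}
\newcommand{\Ec}{{\cal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tq}{\tilde q}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\pf}{\noindent{\it Proof: }}
\newcommand{\qed}{\mbox{$\Box$}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\maketitle

\begin{abstract}
Can dissipation of finite range drive a lattice system to a quantum Hall state at a finite rate? For quadratic fermionic Lindbladians the answer is known to be no. We show that it is no for every Lindbladian: if a gapped, charge conserving ground state on $\Z^2$ is the steady state of a rapidly mixing Lindbladian of finite range, then its Hall conductance is zero. The Lindbladian may be interacting, and need not conserve charge or be translation invariant. The proof uses the notion of a {\it screened} state, one in which no measurement outcome outside a large ball, however unlikely, has an appreciable effect near the center. We prove that rapid mixing to a pure state forces screening, and that screening forces the Hall conductance to vanish. We also apply the second statement to circuits of local measurements with feedback and to frustration-free Hamiltonians.
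\end{abstract}

\section{Introduction}

Consider spins or fermions on $\Z^2$, with finitely many states per site. A {\em Lindbladian} acts on observables by
\begin{equation}\label{lind}
\Lc A=i\sum_z[H_z,A]+\sum_j\Big(L_j^*AL_j-\tfrac12L_j^*L_jA-\tfrac12AL_j^*L_j\Big).
\end{equation}
It has {\em finite range} if the self-adjoint terms $H_z$ and the {\em jump operators} $L_j$ have bounded norms and supports of bounded diameter, with boundedly many acting at each site. It is {\em rapidly mixing} with steady state $\omega$ if there are $C,\kappa,\lambda>0$ such that
\begin{equation}\label{mix}
\norm{e^{t\Lc}A-\omega(A)}\le C(1+r)^\kappa e^{-\lambda t}\norm A
\end{equation}
for all $t\ge0$ and all observables $A$ supported in a ball of radius $r$. Thus every initial state approaches $\omega$ locally at a fixed rate. The use of Lindbladians to prepare entangled pure states was proposed in \cite{Kraus,VWC}. See \cite{CLMP} for background on rapid mixing and \cite{Bardyn} for a survey of the topological setting.

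Quantum Hall states have resisted this method. Budich, Zoller and Diehl \cite{BZD} described a conflict between a nonzero Chern number and the locality of the jump operators. Goldstein \cite{Gold} then proved that a {\em quadratic} fermionic Lindbladian of finite range cannot relax at a finite rate to a unique pure state with nonzero Chern number. His proof reduces the problem to the triviality of flat bands \cite{CMST,DR,Read}, and so depends on a one-particle band structure. Recent studies of the locality of jump operators \cite{TBW} and of feedback circuits for Chern insulators \cite{BPJ} also concern free fermions. To our knowledge it has remained open whether interactions, in the target state or in the dynamics, remove the obstruction.

We prove that they do not. Let $\omega$ be a gapped, charge conserving ground state with nonzero Hall conductance. Then:
\begin{itemize}
\item $\omega$ is not the steady state of any rapidly mixing Lindbladian of finite range (Theorem \ref{t:lind}). We assume no symmetry of the Lindbladian, and we do not assume that its terms preserve $\omega$ one by one.
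\item No repeated round of local gates, measurements and feedback converges to $\omega$ from every initial state faster than all inverse powers of the number of rounds, even with ancillas (Theorem \ref{t:circ}).
\item $\omega$ is not the zero energy state of a frustration-free Hamiltonian of finite range with local topological order (Corollary \ref{c:ff}).
\end{itemize}

All three statements follow from Theorem \ref{t:main}, which says that $\omega$ is not {\it screened}. To prove it we consider the characteristic function $c(\theta)$ of a weighted charge in a square of side $\ell$. In a screened state this charge never deviates from its mean by more than $C\ell$, and hence $-\int\theta^{-2}\log|c(\theta)|\,d\theta\le C\ell$. On the other hand we show that a nonzero Hall conductance gives $|c(\theta)|\le e^{-c\ell\theta}$ for $1\ll\theta\le\sqrt\ell$. The two bounds disagree by a factor $\log\ell$.

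There are related obstructions for Hamiltonians. Kapustin and Fidkowski \cite{KF} proved that commuting projector models have zero Hall conductance; see also \cite{ZLB}, and \cite{LLMS} for states with a strict area law. Bachmann, Du and Fraas \cite{BDF} conjecture the same for all frustration-free models of finite range, and treat translation invariant free fermions. Our third statement is that conjecture under the added hypothesis of local topological order.

Screening is the local topological order condition of Michalakis and Zwolak \cite{MZ}, applied to the supports of the reduced density matrices. Cubitt, Lucia, Michalakis and P\'erez-Garc\'ia \cite{CLMP} derived from rapid mixing an analogous property for the stationary states of truncated Lindbladians. The vectors we must control need not be stationary, so a different argument is needed. We also use a version of the detectability lemma of Aharonov, Arad, Landau and Vazirani \cite{AALV,AAV}, and their device of absorbing projections outside a light cone \cite{AALV2}.

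Section \ref{s:pre} fixes notation. Section \ref{s:scr} defines screening and proves the integral bound. Section \ref{s:dl} proves the detectability lemma that we need, and Section \ref{s:main} proves Theorem \ref{t:main}. Sections \ref{s:lind} and \ref{s:circ} contain the applications, and Section \ref{s:hyp} discusses the hypotheses. The Appendix gives background on the Hall conductance.

\section{Notation and Preliminaries}\label{s:pre}

\subsection{Basic Notation}

We use the $\ell^\infty$ distance on $\Z^2$ and write $B(x,r)$ for the closed ball. Each site carries a finite dimensional Hilbert space, which for fermions is graded by parity. An {\em observable} is an even element of the quasi-local algebra, and $\Ac_X$ is the algebra of observables supported in $X$. For spins every operator is even. An observable commutes with every operator whose support is disjoint from its own. States are even.

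Each site has a self-adjoint {\em charge} $q_x\in\Ac_{\{x\}}$, with $\sup_x\norm{q_x}<\infty$. We write $Q_X=\sum_{x\in X}q_x$ and $Q_g=\sum_xg(x)q_x$. An observable in $\Ac_X$, with $X$ finite, is {\em neutral} if it commutes with $Q_X$.

The letters $C,c$ denote positive constants that may change from line to line. The symbol $O(r^{-\infty})$ means $O(r^{-p})$ for every $p$. A sequence $w_k\ge0$ is {\em rapidly decreasing} if $w_k=O(2^{-pk})$ for every $p$. A family of observables $A_i$ with centers $x_i$ is {\em almost local} if $A_i=\sum_{r\ge0}A_{i,r}$, where $A_{i,r}\in\Ac_{B(x_i,r)}$ and $\sup_i\norm{A_{i,r}}=O((1+r)^{-\infty})$.

\subsection{Insulators and the Hall conductance}

Throughout, $\omega$ is a pure state. We work in its GNS space $\Hc$, with cyclic vector $\psi$.

\begin{Definition}\label{d:ins}
The state $\omega$ is an {\em insulator} if it is a gapped ground state of a Hamiltonian $\sum_zh_z$, where $h_z=\sum_rh_{z,r}$ and the $h_{z,r}\in\Ac_{B(z,r)}$ are neutral and self-adjoint with $\norm{h_{z,r}}\le Ce^{-cr}$. Gapped means that the GNS Hamiltonian has kernel spanned by $\psi$ and spectrum in $\{0\}\cup[\gamma,\infty)$ for some $\gamma>0$.
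\end{Definition}

This Hamiltonian is unrelated to the one in (\ref{lind}). It is used only to obtain the following standard construction \cite{HW,BBDF,KS}, which is proved in the Appendix. Let $V_a=\{x:x_1>a\}$ and $Y_b=\{x:x_2>b\}$.

\begin{Proposition}\label{p:dress}
For an insulator there are self-adjoint observables $K_{z,x}=\sum_rK_{z,x,r}$, with $K_{z,x,r}\in\Ac_{B(z,r)}$ neutral and of norm $O((1+r+|x-z|)^{-\infty})$, such that the following hold. Write $K_z^\Gamma=\sum_{x\in\Gamma}K_{z,x}$.
\begin{enumerate}
\item $\sum_xK_{z,x}=0$, and the almost local observables $\tq_x=q_x-\omega(q_x)-\sum_zK_{z,x}$ satisfy $\tq_x\psi=0$.
\item $\omega([Q_X,A])=0$ for all finite $X$ and $A\in\Ac_X$.
\item $K_z^{Y_b}$ is a sum over $r$ of neutral elements of $\Ac_{B(z,r)}$ of norm $O((1+r+|z_2-b|)^{-\infty})$.
\item The observables $s_{a,b}=i\sum_z[Q_{V_a},K_z^{Y_b}]$ form an almost local family with centers $(a,b)$, and $\sigma=\omega(s_{a,b})$ does not depend on $(a,b)$.
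\end{enumerate}
\end{Proposition}

The number $\sigma$ is the {\em Hall conductance} of $\omega$. Up to normalization this is the Kubo formula; see \cite{KS} and \cite[Proposition 2.4]{Drouot}.

\subsection{The projections $G_X$ associated to a state}

For finite $X$, let $G_X\in\Ac_X$ be the projection onto the support of the reduced density matrix of $\omega$ on $X$. Then $G_X\psi=\psi$, and for every operator $M$ supported in $X$,
\begin{equation}\label{ann}
M\psi=0\quad\Longleftrightarrow\quad MG_X=0 .
\end{equation}
In particular $G_{X'}\le G_X$ when $X\subset X'$. For an insulator $G_X$ is neutral, by statement 2 of Proposition \ref{p:dress}.

\section{Screened states}\label{s:scr}

In this section we define screening and interpret it in terms of measurements. We then show that it places a strict limit on charge fluctuations.

\subsection{Screening and measurements}

\begin{Definition}
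The pure state $\omega$ is {\em screened} if
\[
\norm{G_{B(x,2r)}(A-\omega(A))G_{B(x,2r)}}=O(r^{-\infty})
\]
uniformly in $x$ and in $A\in\Ac_{B(x,r)}$ with $\norm A\le1$.
\end{Definition}

\begin{Proposition}\label{p:steer}
Let $X$ be finite, let $A\in\Ac_X$ be self-adjoint and let $\eps\ge0$. Then $\norm{G_X(A-\omega(A))G_X}\le\eps$ if and only if
\begin{equation}\label{steer}
|\omega(AE)-\omega(A)\omega(E)|\le\eps\,\omega(E)
\end{equation}
for every local observable $E\ge0$ supported outside $X$.
\end{Proposition}

\pf The vector $E^{1/2}\psi$ lies in the range of $G_X$, which gives one direction. For the other, write $\Hc=\Hc_X\otimes\Hc'$. By purity, the local observables outside $X$ are strongly dense in the even operators on $\Hc'$. By Kaplansky's theorem, (\ref{steer}) extends to every positive even $E$ on $\Hc'$. Let $u$ be a unit vector of definite parity in $G_X\Hc_X$. The Schmidt decomposition of $\psi$ gives a vector $u'\in\Hc'$ of definite parity whose partial inner product with $\psi$ is $u$. Taking $E=|u'\rangle\langle u'|$ we get $|\ip u{Au}-\omega(A)|\le\eps$. These vectors suffice, because $G_X(A-\omega(A))G_X$ is even and self-adjoint. \qed

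\subsection{Charge fluctuations}

The decomposition in the proof of statement 2 below is of the kind used in \cite{MZ}.

\begin{Proposition}\label{p:scr}
Let $\omega$ be a screened insulator.
\begin{enumerate}
\item For an almost local family $A_i$ we have $\norm{G_{B(x_i,r)}(A_i-\omega(A_i))G_{B(x_i,r)}}=O(r^{-\infty})$, uniformly in $i$.
\item There is a rapidly decreasing sequence $\eps_k$ such that for all $x$,
\[ \pm\tq_x\le\sum_{k\ge0}\eps_k(1-G_{B(x,2^k)}). \]
\item If $X$ is a rectangle with sides at most $\ell$, then the spectral measure of $Q_X-\omega(Q_X)$ in $\psi$ is supported in $[-C\ell,C\ell]$.
\end{enumerate}
\end{Proposition}

\noindent{\it Proof of 1.} Truncate $A_i$ at radius $\lfloor r/2\rfloor$ and apply the definition.

\noindent{\it Proof of 2.} Put $G_k=G_{B(x,2^k)}$ for $k\ge0$, $G_{-1}=1$, and $E_k=G_{k-1}-G_k$. Statement 1, applied to $\tq_x^2$, shows that $\delta_k=\sup_x\norm{\tq_xG_{k-1}}$ is rapidly decreasing. Hence $(1-G_m)\tq_x(1-G_m)\to\tq_x$ in norm, and $\norm{E_j\tq_xE_k}\le\min(\delta_j,\delta_k)\le(\delta_j\delta_k)^{1/2}$. For any vector $\xi$,
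\[
|\ip\xi{\tq_x\xi}|\le\Big(\sum_k\delta_k^{1/2}\norm{E_k\xi}\Big)^2\le\Big(\sum_j\delta_j^{1/2}\Big)\sum_k\delta_k^{1/2}\norm{E_k\xi}^2 .
\]
Now use $E_k\le1-G_k$.

\noindent{\it Proof of 3.} For each $d\ge1$, at most $C\ell$ sites of $X$ are at distance $d$ from its complement. For such a site $\norm{G_X(q_x-\omega(q_x))G_X}=O(d^{-\infty})$. Summing, $\norm{G_X(Q_X-\omega(Q_X))G_X}\le C\ell$. This is enough, since $G_X$ commutes with $Q_X$ and fixes $\psi$. \qed

\medskip
For a positive integer $\ell$ let $\Lambda=[1,\ell]^2$. Let $g(x)=x_1/\ell$ on $\Lambda$ and $g=0$ elsewhere, and set
\[ c_\ell(\theta)=\omega(e^{i\theta Q_g}). \]

\begin{Corollary}\label{c:log}
For a screened insulator,
\[ \int_\R\log\frac1{|c_\ell(\theta)|}\,\frac{d\theta}{\theta^2}\le C\ell . \]
\end{Corollary}

\pf We have $Q_g=\ell^{-1}\sum_{a=0}^{\ell-1}Q_{\Lambda\cap V_a}$, an average of commuting charges of rectangles. So for some $M\le C\ell$, the spectral measure of $Q_g-\omega(Q_g)+M$ in $\psi$ is supported in $[0,2M]$ and has mean $M$. Its characteristic function $f$ is entire, is bounded by 1 in the upper half-plane, and satisfies $|f|=|c_\ell|$ on $\R$. Jensen's inequality gives $f(iy)\ge e^{-My}$ for $y>0$. The Poisson inequality for bounded analytic functions (see \cite{Koosis}) then gives
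\[
-My\le\log f(iy)\le\frac y\pi\int_\R\frac{\log|c_\ell(\theta)|}{\theta^2+y^2}\,d\theta .
\]
Divide by $y$ and let $y\to0$, using monotone convergence. \qed

\section{Products of projections}\label{s:dl}

Suppose a vector satisfies a family of commuting constraints, and we apply further projections to it. The next lemma bounds the expected number of constraints then violated by the logarithm of the loss of norm. Exponential estimates of this type go back to \cite{AALV}. We need one whose constant, like that in \cite{AAV}, depends only on the pattern of commutation.

\begin{Lemma}\label{l:dl}
Let $\{P_\alpha\}$ be a finite commuting family of orthogonal projections, and let $p_1,\dots,p_m$ be orthogonal projections. Suppose there are pairwise disjoint sets $J(\alpha)\subset\{1,\dots,m\}$, each of size at most $D$, where $D\ge1$, such that $p_j$ commutes with $P_\alpha$ whenever $j\notin J(\alpha)$. If $P_\alpha\xi=\xi$ for all $\alpha$ and $\chi=p_m\cdots p_1\xi\ne0$, then
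\[
\sum_\alpha\frac{\norm{(1-P_\alpha)\chi}^2}{\norm\chi^2}\le(D+1)\log\frac{\norm\xi^2}{\norm\chi^2}.
\]
\end{Lemma}

\pf Call $Z\subset\bigcup_\alpha J(\alpha)$ a {\em record} if it has at most one element in each $J(\alpha)$. Let $S(Z)$ be the set of $\alpha$ for which it has one, and call that element $j_\alpha$. Define $W_Z$ by modifying the product $p_m\cdots p_1$ as follows: for each $\alpha\in S(Z)$, replace $p_{j_\alpha}$ by $1-p_{j_\alpha}$, and delete the factors $p_j$ with $j\in J(\alpha)$ and $j>j_\alpha$.

Consider measuring $p_1,p_2,\dots$ in order, and skipping the rest of $J(\alpha)$ once one of its members has given the outcome 0. Distinct records are distinct histories of this measurement, with Kraus operators $W_Z$. Hence
\begin{equation}\label{rec}
\sum_Z\norm{W_Z\xi}^2\le\norm\xi^2 .
\end{equation}

Fix a set $S$ of indices and put $\Pi_S=\prod_{\alpha\in S}(1-P_\alpha)$. For $\alpha\in S$, substitute $p_j=1-(1-p_j)$ at the largest $j\in J(\alpha)$. In the term where this factor became 1, do the same at the next largest element of $J(\alpha)$, and continue. Do this for every $\alpha\in S$. If all of some $J(\alpha)$ has been deleted in a term, then $1-P_\alpha$ commutes with the remaining factors and annihilates $\xi$. Therefore
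\[
\Pi_S\chi=(-1)^{|S|}\,\Pi_S\sum_{Z:\,S(Z)=S}W_Z\xi .
\]
The sum has at most $D^{|S|}$ terms. With $N=\sum_\alpha(1-P_\alpha)$, Cauchy--Schwarz and (\ref{rec}) give
\[
\ip\chi{(1+D^{-1})^N\chi}=\sum_SD^{-|S|}\norm{\Pi_S\chi}^2\le\norm\xi^2 .
\]
The result follows from Jensen's inequality and $\log(1+D^{-1})\ge(D+1)^{-1}$. \qed

\section{The Hall conductance of a screened state}\label{s:main}

This section proves the result on which the applications rest.

\begin{Theorem}\label{t:main}
A screened insulator has zero Hall conductance.
\end{Theorem}

We assume that $\omega$ is a screened insulator with $\sigma\ne0$ and contradict Corollary \ref{c:log}. In Section \ref{s:5.1} we insert a long product of projections into $c_\ell(\theta)$ without changing its value. In Section \ref{s:5.2} we show that at every stage of this product the constraints are violated by an amount of order $\theta$.

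Let $\ell$ be large and $0\le\theta\le\sqrt\ell$. Put $U=e^{i\theta Q_g}$ and $A^U=UAU^*$. Constants may depend on $\omega$, and so on $\sigma$, but not on $\ell$, $\theta$ or the indices $k,t$ below.

\subsection{A product of projections with a moving front}\label{s:5.1}

Let $\Lambda^+=[-\ell,2\ell]^2$, and let $k_*$ be the largest integer with $2^{k_*}\le\ell^{1/4}$. For $0\le k\le k_*$, a {\em box of level $k$} is a ball $B(y,2^{k+1})$ that meets $\Lambda^+$ and has $y\in2^k\Z^2$. Sort these boxes into 81 {\em classes} according to $y$ modulo $9\cdot2^k$. Two boxes of one class are at distance at least $5\cdot2^k$, so a box of level at most $k$ meets at most one box of the class.

Start with the vector $\varphi_{-1}=U\psi$ and with an integer $b=\lfloor\ell/3\rfloor$, called the {\em front}. To {\em process} a class of level $k$, apply for each of its boxes the projection
\[
P_B=\begin{cases}G_B^U&\text{if }B\subset Y_b\quad\text{({\em twisted})},\\ G_B&\text{otherwise}\quad\text{({\em untwisted})},\end{cases}
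\]
and then increase $b$ by $2^{k+2}$. The increase equals the diameter of a box. So a box that has been used untwisted is disjoint from $Y_b$ ever after.

We perform steps $t=0,\dots,n-1$, where $n=\lfloor\ell/4000\rfloor$. In step $t$ we go through the levels $k\le k_*$ for which $4^k$ divides $t$, in decreasing order, and process all classes of each. Let $\varphi_t$ be the vector at the end of step $t$. The total increase of the front is at most
\[
\sum_{k\le k_*}324\cdot2^k(4^{-k}n+1)\le648(n+2^{k_*})\le\ell/3 ,
\]
so that always $\ell/3-1\le b\le2\ell/3$.

When $\varphi_t\ne0$, write $\av\cdot_t$ for the expectation in $\varphi_t/\norm{\varphi_t}$ and set
\[ v_k(t)=\sum_{B\text{ of level }k}\av{1-P_B}_t . \]
Here $P_B$ is the projection most recently applied for $B$. For $k>k_*$ put $v_k(t)=0$.

\begin{Lemma}\label{l:circ}\
\begin{enumerate}
\item $\varphi_t=A_t\psi$ with $A_t\in\Ac_{\Lambda^+}$ neutral.
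\item $c_\ell(\theta)=\ip\psi{\varphi_{n-1}}$.
\item If $c_\ell(\theta)\ne0$, then $\sum_{t=0}^{n-1}v_k(t)\le C\,64^k\log(1/|c_\ell(\theta)|)$.
\end{enumerate}
\end{Lemma}

\noindent{\it Proof of 1.} Suppose the current vector is $A\psi$, with $A$ neutral and supported in a set $X\supset\Lambda$. If $B$ is disjoint from $X$, then $P_B=G_B$ commutes with $A$ and fixes $\psi$. So processing a class of level $k$ enlarges $X$ by at most $2^{k+2}$. The total enlargement is at most $\ell/3$.

\noindent{\it Proof of 2.} A twisted projection is supported away from every untwisted projection applied before it. We may therefore reorder the product so that all twisted projections act first. These fix $U\psi$. The untwisted ones fix $\psi$, and disappear from the inner product.

\noindent{\it Proof of 3.} By 2, no $\varphi_t$ vanishes. The numbers $d_t=\log(\norm{\varphi_{t-1}}^2/\norm{\varphi_t}^2)$ are nonnegative, and their sum is at most $2\log(1/|c_\ell(\theta)|)$.

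Fix $t$ and a class of level $k$. It was last processed in step $s=4^k\lfloor t/4^k\rfloor$. Apply Lemma \ref{l:dl} with the projections of this class as the $P_\alpha$, and all later projections up to the end of step $t$ as the $p_j$. The latter have level at most $k$, so each meets at most one box of the class. A box of the class meets at most $C4^k$ of them per step, and there are at most $4^k$ steps. We may thus take $D=C16^k$. Summing over the classes,
\[ v_k(t)\le C16^k(d_s+\dots+d_t). \]
When we sum over $t$, each $d_u$ occurs at most $4^k$ times. \qed

\subsection{A lower bound for the violations}\label{s:5.2}

The twisted constraints above the front and the untwisted ones below it differ by a magnetic flux $\theta$ spread along the front, together with a defect at one point. By the St\v{r}eda formula \cite{Streda} this flux should bind a charge of size $|\sigma|\theta$, whereas $\varphi_t$ has the same total charge as $\psi$. The next lemma makes this precise.

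\begin{Lemma}\label{l:streda}
There is a rapidly decreasing sequence $w_k$, independent of $\ell,\theta,t$, such that whenever $\varphi_t\ne0$,
\[ \theta\le C+\sum_kw_kv_k(t). \]
\end{Lemma}

\pf Let $b$ be the front at the end of step $t$, and drop $t$ from the notation. The function $\tilde g=\ell^{-1}\sum_{a=0}^{\ell-1}1_{V_a}$ is $\ell^{-1}$-Lipschitz. For neutral $A\in\Ac_{B(z,r)}$ we have $[Q_{\tilde g},A]=[Q',A]$, where
\[
Q'=\sum_{x\in B(z,r)}(\tilde g(x)-\tilde g(z))q_x,\qquad\norm{Q'}\le C(1+r)^3/\ell .
\]
Call a ball {\em regular} if it lies in the rows $1\le x_2\le\ell$ and avoids the column $x_1=\ell$. On a regular ball $g-\tilde g$ is constant, so $A^U=e^{i\theta Q'}Ae^{-i\theta Q'}$. In that case
\begin{align}
\norm{A^U-A}&\le C\theta(1+r)^3\ell^{-1}\norm A,\label{tw1}\\
\norm{A^U-A-i\theta[Q_{\tilde g},A]}&\le C\theta^2(1+r)^6\ell^{-2}\norm A.\label{tw2}
\end{align}

{\it Step 1: comparison of projections.} Let $e_k(x)=1-G_{B(x,2^k)}$ for $x\notin Y_b$, and $e_k(x)=1-G_{B(x,2^k)}^U$ for $x\in Y_b$. We claim that for all $k\ge0$,
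\begin{equation}\label{comp}
\sum_x\av{e_k(x)}\le C4^kv_k+C2^{8k}.
\end{equation}
By statement 1 of Lemma \ref{l:circ}, only those $x$ for which $B(x,2^k)$ meets $\Lambda^+$ contribute. If $k>k_*$ there are at most $C(\ell+2^k)^2\le C2^{8k}$ of them, and we are done.

Let $k\le k_*$. For each contributing $x$ choose a box $B\supset B(x,2^k)$ of level $k$. Each box is chosen at most $C4^k$ times. If $x\in Y_b$, then $P_B$ is twisted. Since $P_B$ was applied, the front has risen by at most $\sum_{j\le k}324\cdot2^j4^{k-j}\le648\cdot4^k$. So if $x_2\le b-648\cdot4^k$, then $P_B$ is untwisted. In both cases $e_k(x)\le1-P_B$.

For the remaining $x$ we have $e_k(x)\le1-G_B$, and therefore
\[ \av{e_k(x)}\le2\av{1-P_B}+2\norm{G_B^U-G_B}^2 . \]
These boxes lie in the rows $1\le x_2\le\ell$, because $4^k\le\sqrt\ell$. The last term vanishes unless $B$ meets $\Lambda$, which leaves at most $C\ell4^k$ sites $x$. For all but $C8^k$ of these, $B$ is regular. By (\ref{tw1}) and $\theta^2\le\ell$, the last terms sum to at most
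\[ C\ell4^k\cdot\theta^264^k\ell^{-2}+C8^k\le C2^{8k}. \]
This proves (\ref{comp}).

{\it Step 2: conservation of charge.} For local neutral $A$, statement 1 of Proposition \ref{p:dress} gives
\[
\sum_x\tq_xA\psi=\sum_x[q_x,A]\psi-\sum_z\sum_x[K_{z,x},A]\psi=0,
\]
with all sums absolutely convergent. Hence $\sum_x\av{\tq_x}=0$. Since $q_x^U=q_x$, it follows that
\[
\sum_{x\notin Y_b}\av{\tq_x}+\sum_{x\in Y_b}\av{\tq_x^U}=-\av\Delta,\qquad\Delta=\sum_z\big((K_z^{Y_b})^U-K_z^{Y_b}\big).
\]
Apply statement 2 of Proposition \ref{p:scr} to the first sum, and its conjugate by $U$ to the second. We get
\begin{equation}\label{upper}
|\av\Delta|\le\sum_k\eps_k\sum_x\av{e_k(x)} .
\end{equation}

{\it Step 3: expansion of $\Delta$.} We claim that
\begin{equation}\label{expand}
\Big\|\Delta-\frac\theta\ell\sum_{a=0}^{\ell-1}s_{a,b}\Big\|\le C .
\end{equation}
The operator inside the norm is the sum of $A^U-A-i\theta[Q_{\tilde g},A]$ over the pieces $A\in\Ac_{B(z,r)}$ in statement 3 of Proposition \ref{p:dress}. With $\rho=1+r+|z_2-b|$ we have $\norm A=O(\rho^{-\infty})$. A piece contributes zero unless its ball meets the strip $1\le x_1\le\ell$. For given $r$ and $z_2$, this leaves at most $\ell+2r$ values of $z_1$.

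By (\ref{tw2}), the pieces with regular balls contribute at most $C\theta^2/\ell\le C$ in total. Any other piece contributes at most $(2+C\theta\rho^3/\ell)\norm A\le C\rho^3\norm A$. Its ball either meets the column $x_1=\ell$, which allows $2r+1$ values of $z_1$, or leaves the rows $1\le x_2\le\ell$, which forces $\rho\ge\ell/4$. In either case at most $C\rho$ values of $z_1$ contribute. Summing over $r$ and $z_2$ gives (\ref{expand}).

{\it Step 4: the Hall conductance.} By statement 1 of Proposition \ref{p:scr} we can fix $k_0$, independent of $\ell$, such that $\norm{G(s_{a,b}-\sigma)G}\le|\sigma|/4$ for $G=G_{B(x,2^{k_0})}$ and $x=(a,b)$. As $x\notin Y_b$, we have $1-G=e_{k_0}(x)$. Thus
\[
|\av{s_{a,b}}-\sigma|\le\frac{|\sigma|}4+C\av{e_{k_0}(x)}^{1/2}\le\frac{|\sigma|}2+C\av{e_{k_0}(x)} .
\]
With (\ref{expand}) and $\theta\le\ell$, this gives
\[ \frac{|\sigma|\theta}2\le C+|\av\Delta|+C\sum_x\av{e_{k_0}(x)} . \]
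The lemma now follows from (\ref{upper}) and (\ref{comp}). \qed

\subsection{Proof of Theorem \ref{t:main}}

Suppose $c_\ell(\theta)\ne0$. Sum Lemma \ref{l:streda} over $t$ and use statement 3 of Lemma \ref{l:circ}. Since $\sum_kw_k64^k<\infty$,
\[ n\theta\le Cn+C\log\frac1{|c_\ell(\theta)|}. \]
As $n\ge c\ell$, there is a $\theta_0>0$, independent of $\ell$, such that
\[ |c_\ell(\theta)|\le e^{-c\ell\theta}\qquad\text{for }\theta_0\le\theta\le\sqrt\ell . \]
This also holds when $c_\ell(\theta)=0$. The integrand in Corollary \ref{c:log} is nonnegative, so
\[ c\,\ell\log(\sqrt\ell/\theta_0)\le C\ell , \]
which is false for large $\ell$. \qed

\section{Application to Lindbladians}\label{s:lind}

In this section we show that a pure, rapidly attracting steady state is screened. In (\ref{lind}), let $H_z$ be even and supported in $B(z,R)$, and let each $L_j$ be even or odd and supported in $B(x_j,R)$, where $R\ge1$.

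\begin{Theorem}\label{t:lind}
If a Lindbladian of finite range is rapidly mixing with a pure steady state $\omega$, then $\omega$ is screened. Consequently, if $\omega$ is an insulator, its Hall conductance is zero.
\end{Theorem}

Write $\Lc=\delta+\sum_j\Dc_j$, where $\delta=i\sum_z[H_z,\cdot\,]$, and put $T_t=e^{t\Lc}$ and $\alpha_t=e^{t\delta}$. The maps $T_t$ form a strongly continuous semigroup of unital completely positive maps on observables. We use the Lieb--Robinson bound in the following form \cite{Poulin,NVZ,NSY}.
\begin{itemize}
\item[(LR)] There is $v>0$ such that, if $A$ has definite parity and is supported in $B(x,r)$, then $\alpha_t(A)$ lies within $C(1+r)^2e^{v|t|-d}\norm A$ of an operator of the same parity and no larger norm supported in $B(x,r+d)$. The same holds for $T_tA$ when $A$ is even and $t\ge0$.
\end{itemize}
The proof for spins applies to fermions, since each $\Dc_j$ annihilates the observables supported away from $B(x_j,R)$. By (LR), evolved observables have exponential tails, and for such observables
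\begin{equation}\label{deriv}
\frac d{ds}\,\alpha_{-s}(T_sA)=\sum_j\alpha_{-s}(\Dc_jT_sA).
\end{equation}
We shall show that the right side is small on the range of $G_X$ when $X$ is large. The hypotheses of Theorem \ref{t:lind} are in force for the rest of the section.

\subsection{The steady state is dark}

In finite dimensions the following fact is well known \cite{Kraus}.

\begin{Lemma}\label{l:dark}
Without changing $\Lc$, we may assume that $\alpha_t(L_j)\psi=0$ for all $j$ and all real $t$.
\end{Lemma}

\pf By (\ref{mix}), $\omega\circ T_t=\omega$. Fix $j$ and let $JA=L_j^*AL_j$. The semigroup $T'_t$ generated by $\Lc-J$ is positive, by the Trotter formula. Duhamel's formula gives
\[ \omega=\omega\circ T'_t+\int_0^t\omega\circ J\circ T'_s\,ds . \]
Both terms are positive functionals, and remain so when extended by zero to odd operators. By purity the integral is a multiple of $\omega$. Dividing by $t$ and letting $t\to0$, we find that $\omega(L_j^*\cdot L_j)$ is a multiple of $\omega$. By irreducibility $L_j\psi=c_j\psi$, and $c_j=\omega(L_j)$ vanishes if $L_j$ is odd.

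Replacing $L_j$ by $L_j-c_j$ changes $\Dc_j$ by a commutator with an element of $\Ac_{B(x_j,R)}$, which we absorb into $\delta$. Now $L_j\psi=0$, so $\omega\circ\Dc_j=0$ for all $j$, and hence $\omega\circ\delta=0$ on local operators. Thus $\omega$ is $\alpha_t$-invariant, and $\norm{\alpha_t(L_j)\psi}^2=\omega(L_j^*L_j)=0$. \qed

\subsection{Jump operators on the range of $G_X$}

We cannot apply (\ref{ann}) to a spatial truncation of $\alpha_t(L_j)$, since a truncation annihilates $\psi$ only approximately. We use analyticity for short times, and then rapid mixing for longer ones.

\begin{Lemma}\label{l:short}
There is $\beta>0$ such that for all $j$, $u>0$ and real $t$,
\[ \norm{\alpha_t(L_j)G_{B(x_j,u)}}\le C\exp\big(-c\,u\,e^{-\pi|t|/(2\beta)}\big). \]
\end{Lemma}

\pf We may assume $u\ge3R$. For interactions of finite range one has $\norm{\delta^m(L_j)}\le C^{m+1}m!$ (see the proof of \cite[Theorem 6.2.4]{BR}). Since $\alpha_t$ is isometric for real $t$, the function $t\mapsto\alpha_t(L_j)$ extends analytically to a strip $|{\rm Im}\,t|<\beta$, with a bound independent of $j$.

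By Lemma \ref{l:dark}, $\delta^m(L_j)\psi=0$, and $\delta^m(L_j)$ is supported in $B(x_j,(2m+1)R)$. By (\ref{ann}), the function $\alpha_t(L_j)G_{B(x_j,u)}$ vanishes at $t=0$ to order at least $u/(3R)$. The map $t\mapsto\tanh(\pi t/(4\beta))$ takes the strip conformally onto the unit disc. By the Schwarz lemma, the norm is at most $C|\tanh(\pi t/(4\beta))|^{u/(3R)}$. Finally, $\tanh y\le1-e^{-2y}$ for $y\ge0$. \qed

\medskip
Fix $p>0$. For large $r$ put $S=\lambda^{-1}(p+\kappa+1)\log r$ and
\[ m(u)=\sup_j\ \sup_{0\le s\le S}\norm{\alpha_{-s}(L_j)G_{B(x_j,u)}} . \]
This is a bounded nonincreasing function of $u$. Constants below may depend on $p$.

\begin{Lemma}\label{l:long}
For large $r$ we have $m(r/2)^2\le Cr^{-p}$.
\end{Lemma}

\pf Let $\rho=(\log r)^2$ and $\eta=\lambda\beta/(4\pi)$. We show that for large $r$ and all $u\ge r/4$,
\begin{equation}\label{iter}
m(u+\rho)^2\le r^{-p}+r^{-\eta}m(u)^2 .
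\end{equation}
Starting at $u=r/4$ and applying this $\lceil p/\eta\rceil$ times proves the lemma.

Fix an index $i$, a time $s_0\in[0,S]$ and a unit vector $\xi$ in the range of $G_{B(x_i,u+\rho)}$. Let $A=\alpha_{-s_0}(L_i^*L_i)$, so that $A\ge0$ and $\omega(A)=0$. For $0\le s\le S$ put
\[
A_s=\alpha_{-s}(T_sA)\ge0,\qquad f(s)=\ip\xi{A_s\xi},\qquad f_*=\max_{[0,S]}f .
\]
Since $f(0)=\norm{\alpha_{-s_0}(L_i)\xi}^2$, it is enough to bound $f_*$ by the right side of (\ref{iter}).

By (LR), $A$ is within $O(r^{-\infty})$ of an element of $\Ac_{B(x_i,\rho)}$. So (\ref{mix}) gives
\begin{equation}\label{As}
\norm{A_s}\le C\rho^\kappa e^{-\lambda s},\qquad0\le s\le S .
\end{equation}
In particular $f(S)=o(r^{-p})$. Also $\norm{A_s}\le\norm A\le C$.

Now compute $f'$ by (\ref{deriv}). By (LR), the terms with $|x_j-x_i|>\rho$ total $O(r^{-\infty})$. There are at most $C\rho^2$ other terms. For one of them write $L=\alpha_{-s}(L_j)$ and $\mu=\norm{L\xi}$. The term equals
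\[ \ip{L\xi}{A_sL\xi}-{\rm Re}\,\ip{L^*L\xi}{A_s\xi}. \]
Positivity gives $\norm{A_s\xi}^2\le\norm{A_s}f(s)$, so its modulus is at most
\begin{equation}\label{term}
C\norm{A_s}^{1/2}\big(\mu^2+\mu f_*^{1/2}\big).
\end{equation}
The vector $\xi$ lies in the range of $G_{B(x_j,u)}$. If $s\le(\beta/\pi)\log r$, Lemma \ref{l:short} gives $\mu\le Ce^{-c\sqrt r}$, so (\ref{term}) is $O(r^{-\infty})$. For larger $s$ we use $\mu\le m(u)$ and (\ref{As}), which bound (\ref{term}) by $C\rho^{\kappa/2}r^{-2\eta}(m(u)^2+f_*)$. Hence for large $r$,
\[
f_*\le f(S)+\int_0^S|f'(s)|\,ds\le\tfrac12r^{-p}+\tfrac12r^{-\eta}\big(m(u)^2+f_*\big).
\]
Moving the last term to the left gives (\ref{iter}). \qed

\subsection{Proof of Theorem \ref{t:lind}}

Let $A\in\Ac_{B(x,r)}$ with $\norm A\le1$, and let $G=G_{B(x,2r)}$. By (\ref{mix}) and the choice of $S$, we have $\norm{\alpha_{-S}(T_SA)-\omega(A)}\le Cr^{-p}$. Integrating (\ref{deriv}),
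\[
\norm{G(A-\omega(A))G}\le Cr^{-p}+\int_0^S\sum_j\norm{G\,\alpha_{-s}(\Dc_jT_sA)\,G}\,ds .
\]
The terms with $|x_j-x|>3r/2$ total $O(r^{-\infty})$, by (LR). For the other $O(r^2)$ indices, $G\le G_{B(x_j,r/2)}$. Each of the three products that make up $\Dc_j$ begins with $L_j^*$ or ends with $L_j$, so each of these terms is at most $Cm(r/2)$. By Lemma \ref{l:long},
\[ \norm{G(A-\omega(A))G}\le Cr^{2-p/2}\log r . \]
Since $p$ was arbitrary, $\omega$ is screened. The second assertion follows from Theorem \ref{t:main}. \qed

\section{Application to Circuits and Frustration-Free Hamiltonians}\label{s:circ}

In the two settings of this section, screening can be verified in a few lines.

\subsection{Measurement and feedback}

Attach a finite dimensional ancilla to each site. A {\em round} is a composition of finitely many layers, each a product of channels acting on disjoint sets of bounded diameter. For fermions the Kraus operators have definite parity. This covers local gates, resets and measurements, and local feedback on records stored in the ancillas. We write $\Ec$ for the action of a round on observables, and keep the notation $\Ac_X$ for the original system.

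\begin{Theorem}\label{t:circ}
Let $\omega$ be an insulator and $\Ec$ a round. Suppose that for some $\kappa$ and some $f(n)=O(n^{-\infty})$,
\[ \norm{\Ec^nA-\omega(A)}\le(1+r)^\kappa f(n)\norm A \]
for all $n$, $x$, $r$ and $A\in\Ac_{B(x,r)}$. Then the Hall conductance of $\omega$ is zero.
\end{Theorem}

\pf Let $\nu$ be an $\Ec$-invariant state of the enlarged system, obtained as a limit point of Ces\`aro averages. By hypothesis $\nu$ agrees with $\omega$ on the original system. Let $v\ge1$ bound the distance by which $\Ec$ enlarges supports, and put $n=\lfloor r/(2v)\rfloor$.

Take a self-adjoint $A\in\Ac_{B(x,r)}$ and a local observable $E\ge0$ of the original system supported outside $B(x,2r)$. Their light cones over $n$ rounds are disjoint. So $\Ec^n(AE)=\Ec^n(A)\Ec^n(E)$, where the factors commute and the second is positive. Therefore
\[
|\omega(AE)-\omega(A)\omega(E)|=\big|\nu\big((\Ec^nA-\omega(A))\,\Ec^nE\big)\big|\le(1+r)^\kappa f(n)\norm A\,\omega(E).
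\]
By Proposition \ref{p:steer}, $\omega$ is screened, and Theorem \ref{t:main} applies. \qed

\subsection{Frustration-free Hamiltonians}

Let $\Phi_z\ge0$ be observables of finite range with $\omega(\Phi_z)=0$. For finite $X$, let $G'_X$ project onto the common kernel of those supported in $X$. The family has {\em local topological order} \cite{MZ} if
\[ \norm{G'_{B(x,2r)}(A-\omega(A))G'_{B(x,2r)}}=O(r^{-\infty})\norm A \]
uniformly in $x$ and $A\in\Ac_{B(x,r)}$.

\begin{Corollary}\label{c:ff}
If an insulator admits such a family with local topological order, its Hall conductance is zero.
\end{Corollary}

\pf By (\ref{ann}) we have $G_X\le G'_X$, so $\omega$ is screened. \qed

\medskip
The $\Phi_z$ need not commute or conserve charge, and no gap is required of their sum or of its restrictions to finite regions.

\section{The role of the hypotheses}\label{s:hyp}

Goldstein's constructions \cite{Gold} show that two hypotheses of Theorem \ref{t:lind} are essential. Jump operators with exponential tails can prepare a Chern insulator exactly at a finite rate. Jump operators of finite range can prepare, at a finite rate, a mixed state that is locally as close as desired to a Chern insulator, with a range that grows with the accuracy.

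We have not treated Lindbladians that relax more slowly than exponentially. The proof of Lemma \ref{l:long} uses the exponential rate to gain a power of $r$ in logarithmic time. We have also used the conserved charge of the target state throughout. We do not know whether an interacting Lindbladian of finite range can rapidly prepare a chiral state that has no conserved charge, such as the $p+ip$ superconductor.

\appendix
\section{The Hall conductance}

We prove Proposition \ref{p:dress}, following \cite{HW,BBDF,KS}. Let $\tau_t$ be the dynamics of the Hamiltonian in Definition \ref{d:ins}. Choose a real Schwartz function $F$ with $\int F=1$ whose Fourier transform is supported in $(-\gamma,\gamma)$. Put
\[
W(t)=\int_{-\infty}^tF(s)\,ds-1_{(0,\infty)}(t),\qquad K_{z,x}=\int W(t)\,\tau_t(i[h_z,q_x])\,dt .
\]
Then $\norm{K_{z,x}}\le Ce^{-c|x-z|}$. The function $W$ decays faster than any power. So by the Lieb--Robinson bound for exponentially decaying interactions \cite{NSY}, $K_{z,x}$ is within $O(r^{-\infty})$ of its trace preserving conditional expectation onto $\Ac_{B(z,r)}$. These expectations commute with the charge symmetry. Their successive differences are the required $K_{z,x,r}$.

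\noindent{\it Proof of 1.} Neutrality of $h_z$ gives $\sum_xK_{z,x}=0$. Integration by parts gives $\tq_x=\int F(t)\tau_t(q_x)\,dt-\omega(q_x)$, which annihilates $\psi$ because of the gap.

\noindent{\it Proof of 2.} By 1, $\omega([\tq_x,A])=0$. Summing over $x\in\Gamma$ gives, for almost local $A$,
\begin{equation}\label{ward}
\sum_{x\in\Gamma}\omega([q_x,A])=\sum_z\omega([K_z^\Gamma,A]).
\end{equation}
Take $\Gamma=\Z^2$.

\noindent{\it Proof of 3.} Use the pieces $\sum_{x\in Y_b}K_{z,x,r}$ if $z\notin Y_b$, and $-\sum_{x\notin Y_b}K_{z,x,r}$ if $z\in Y_b$.

\noindent{\it Proof of 4.} A neutral element of $\Ac_{B(z,r)}$ commutes with $Q_{V_a}$ unless $|z_1-a|\le r+1$. Together with 3, this shows that the family $s_{a,b}$ is almost local. Next,
\[ \omega(s_{a-1,b})-\omega(s_{a,b})=i\sum_{x:\,x_1=a}\ \sum_z\omega([q_x,K_z^{Y_b}]), \]
and the double sum converges absolutely. The inner sum vanishes by (\ref{ward}) with $A=q_x$. So $\omega(s_{a,b})$ does not depend on $a$. By (\ref{ward}) again,
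\[ \omega(s_{a,b})=i\sum_{z,z'}\omega([K_{z'}^{V_a},K_z^{Y_b}]). \]
This expression only changes sign when the roles of the two coordinates are exchanged. The same argument therefore shows that it does not depend on $b$. \qed

\end{document}
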